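\documentclass[onecolumn,american]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{The exact action for the height in Kardar-Parisi-Zhang (KPZ) type
growth equations and its critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this work we determine when the classical (height only) action of a growing
surface gives the true probability of a height history, and what replaces it
when it does not. We treat every smooth convex nonlinearity of growth
$|\nabla h|^q$ in dimension $d\ge2$, both at weak noise and in the weakly
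asymmetric hydrodynamic limit at fixed noise. For $q<1+2/d$ we prove a large
deviation principle whose rate is the classical action, with the nonlinearity
replaced by an explicit Gaussian average. No other term is generated. For
$q>1+2/d$ we prove that the exact action is one sided and convex: slowing the
surface has the classical cost, while any acceleration is free. Thus the
geometric equation, with nonlinearity $\sqrt{1+|\nabla h|^2}$, has a classical
action in every dimension $d\ge2$, but its small gradient expansion loses half
of the action for $d\ge3$. In the supplement we show that, at weak noise, the
action vanishes identically for $d\ge2$ if the noise also couples to the tilt.
\end{abstract}
\maketitle

\section{Introduction}

A surface that grows by random deposition is one of the simplest systems kept
far from equilibrium. In units where the diffusion coefficient is one, its
height obeys
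\begin{equation}
\partial_t h=\nabla^2h+H(\nabla h)+\xi, \label{eq:growth}
\end{equation}
with $\xi$ a Gaussian noise. Deposition along the normal at rate $\Gamma>0$
gives the \emph{geometric} nonlinearity $H(p)=\Gamma\sqrt{1+|p|^2}$. Expanding
it gives $H(p)=\Gamma(1+|p|^2/2)$, the KPZ equation \cite{KPZ}, which also
describes directed polymers and driven lattice gases \cite{Corwin}.

Eq.~(\ref{eq:growth}) is often studied through a path integral. Removing the
response field from the Martin-Siggia-Rose action \cite{MSR} leaves an action of
Onsager-Machlup type \cite{OM} for the height alone. Goldstein \cite{Goldstein}
carried this out for the KPZ equation, argued at one loop that further terms are
generated, and proposed a variant with tilt dependent noise. The same action
underlies weak noise theory \cite{Fogedby,MSV}. These derivations are formal,
and they do not decide whether the action survives removal of the cutoff.

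For quadratic $H$ the Cole-Hopf transformation is available. With it, Lin and
Tsai proved that the classical action is the rate function in $d=1$
\cite{LinTsai}, and Le Doussal recently gave a diagrammatic treatment of $d=2$
\cite{LeDoussal}. For $d>2$, Kolokolov and Korshunov \cite{KK} observed that the
optimal fluctuation in one tail of the one point height shrinks to the cutoff
scale; see also \cite{MSV}. For $H$ of growth $|p|^q$ the closest results are
deterministic. Cirant and Goffi \cite{CG} proved that, for $1+2/(d+2)<q<2$ and
$r>(d+2)(q-1)/q$, an $L^r$ bound on the force controls $\partial_th$ and $D^2h$
in $L^r$. They conjectured that this fails below that exponent. The self-similar
solutions of \cite{BSW} are a related instability. Whether a formal action must
be replaced by its lower semicontinuous envelope has been studied for
conservative equations \cite{FG,Heydecker}.

In this work we find the exact action for general convex $H$, with no Cole-Hopf
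transformation, on both sides of the threshold $q=1+2/d$ (Theorem~\ref{thm:main}).
The main new step is a construction showing that, above the threshold, forces
of arbitrarily small $L^2$ norm can imitate any positive source
(Proposition~\ref{prop:relax}). For $r=2$ this also confirms the failure
conjectured in \cite{CG}. The supplement treats tilt dependent noise
(Theorem~\ref{thm:mult}).

\section{Main calculations}

Fix $d\ge2$, $T>0$ and a smooth function $h_0$ on $\T=\R^d/\mathbb Z^d$. Put
$Q=[0,T]\times\T$ and write $\|\cdot\|_r$ for the norm of $L^r(Q)$. We assume
that $H$ is smooth and convex and that, for some $q\ge1$,
\begin{equation}
c|p|^q-C\le H(p)\le C(1+|p|^q). \label{eq:H}
\end{equation}
Let $\varphi\in C_c^\infty(\R^d)$ be radial with $\int\varphi=1$, let
$\varphi_L=L^d\varphi(L\,\cdot)$, and let $W$ be a cylindrical Wiener process on
$L^2(\T)$. For positive amplitudes $a_L\to a\in[0,\infty)$ consider
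\begin{equation}
dh_L=\big[\nabla^2h_L+H(\nabla h_L)\big]dt+\sqrt{\eps}\,\varphi_L*dW,\qquad
h_L(0)=h_0,\qquad \eps=a_L^2L^{-d}. \label{eq:model}
\end{equation}
The function $Lh_L(t/L^2,x/L)$ solves Eq.~(\ref{eq:growth}) on a torus of side
$L$, with nonlinearity $H/L$ and with noise of amplitude $a_L$ and correlation
length of order one. So $a>0$ is the weakly asymmetric scaling of macroscopic
fluctuation theory \cite{MFT}, and $a=0$ is a weak noise limit.

Formally, the Gaussian integral over the response field gives the weight
$\exp\{-\frac1{2\eps}\int(\partial_th-\nabla^2h-H(\nabla h))^2\}$. (The result is
a perfect square. In the notation of \cite{Goldstein} its quartic coefficient is
therefore $\Gamma^2/16\Delta$, not $\Gamma^2/4\Delta$.) Two effects modify this
weight. The first is that the modes near the cutoff add a Gaussian slope to
$\nabla h$. We therefore set
\begin{equation}
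K(p)=\E H(p+Z),\qquad
Z\sim\mathcal N\Big(0,\frac{a^2\int\varphi^2}{2d}\,\mathrm{Id}\Big),\qquad
\cE(h)=\partial_th-\nabla^2h-K(\nabla h). \label{eq:K}
\end{equation}
The function $K$ is smooth and convex and satisfies (\ref{eq:H}). Let $\cW$ be
the Sobolev space of $h$ with $h,\partial_th,D^2h\in L^2(Q)$. The
\emph{classical action} is
\begin{equation}
S(h)=\tfrac12\int_Q\cE(h)^2\quad\text{if }h\in\cW,\ h(0)=h_0,\qquad
S(h)=\infty\quad\text{otherwise}. \label{eq:S}
\end{equation}

The second effect is concentration of the noise, which leads to the \emph{one
sided action}
\begin{equation}
S_-(h)=\inf\big\{\tfrac12\|f\|_2^2:\ f\ge0,\ \cE(h)\ge-f\big\}. \label{eq:Sminus}
\end{equation}
Here $h\in L^1(Q)$ must have $\nabla h\in L^q([0,T']\times\T)$ for all $T'<T$;
otherwise $S_-(h)=\infty$. The inequality means that
\[
-\int_Q\big[h(\partial_t\psi+\nabla^2\psi)+K(\nabla h)\psi\big]
-\int_\T h_0\psi(0)\ \ge\ -\int_Qf\psi
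\]
for all smooth $\psi\ge0$ that vanish near $t=T$. For smooth $h$ with $h(0)=h_0$
we have $S_-(h)=\frac12\int_Q\min(\cE(h),0)^2$. Since $\cE$ is concave in $h$,
the functional $S_-$ is convex. The following is our main result.

\begin{theorem}\label{thm:main}
Let
\begin{equation}
I=\begin{cases}S,& q<1+2/d,\\ S_-,& q>1+2/d.\end{cases} \label{eq:I}
\end{equation}
Then for every $h\in L^1(Q)$,
\begin{equation}
\lim_{\delta\to0}\liminf_{L\to\infty}\eps\log\PP(\|h_L-h\|_1<\delta)
=\lim_{\delta\to0}\limsup_{L\to\infty}\eps\log\PP(\|h_L-h\|_1<\delta)=-I(h).
\label{eq:tube}
\end{equation}
If $q<1+2/d$, then $h_L$ satisfies the full large deviation principle in
$L^1(Q)$, and $S$ has compact level sets.
\end{theorem}

For example, take $h_0=0$ and uniform growth $h=ct$. Below the threshold the
cost is $T(c-K(0))^2/2$ for every $c$. Above it, this remains true for $c<K(0)$,
but every $c\ge K(0)$ costs nothing. In particular $h_L$ is then not
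exponentially tight, which is why the theorem is stated in the local form
(\ref{eq:tube}).

\section{Analysis of the action in Eq.~(\ref{eq:I})}

We first average over the fast modes and bound the cost of a history from below.
We then construct histories that attain these bounds.

\subsection{Preliminaries}

Let $k_t$ be the heat kernel of $\R^d$ and let
$Pg(t)=\int_0^te^{(t-u)\nabla^2}g(u)\,du$. We use the following standard linear
facts \cite{LSU}.
\begin{enumerate}
\item[(P1)] $P$ and $\nabla P$ are compact on $L^1(Q)$. Also
$\nabla P:L^r(Q)\to C(Q)$ is compact for $r>d+2$.
\item[(P2)] $\nabla P:L^r\to L^{r^*}$ is bounded for $1<r<d+2$, where
$1/r^*=1/r-1/(d+2)$. The map $P:L^2\to\cW$ is bounded, and so is
$\nabla:\cW\to L^{2(d+2)/d}$.
\item[(P3)] If $\|b\|_\infty^2t\le1$, the kernel $k^b$ of
$\partial_t-\nabla^2-b\cdot\nabla$ over a time interval of length $t$ satisfies
$|k^b-k_t|\le C\|b\|_\infty\sqrt t\,k_{2t}$ and
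$|\nabla_xk^b|\le Ct^{-1/2}k_{2t}$. This follows by summing the Duhamel series,
using $|\nabla k_t|\le Ct^{-1/2}k_{2t}$.
\end{enumerate}

Convexity and (\ref{eq:H}) give $|\nabla H(p)|\le C(1+|p|^{q-1})$. For $q>1$
they also give
\begin{equation}
H(p)-\nabla H(p)\cdot(p-p_0)\le C_R-c|p|^q\qquad(|p_0|\le R). \label{eq:coercive}
\end{equation}
Indeed, the left side is at most $H(p_0+up)-u\nabla H(p)\cdot p\le
H(p_0+up)-u(H(p)-H(0))$, and we take $u>0$ small. The same bounds hold for $K$.

For $f\in L^2(Q)$ let $h_L^f$ solve Eq.~(\ref{eq:model}) with the additional
force $\varphi_L*f$. Put
$z_L=\sqrt\eps\int_0^te^{(t-u)\nabla^2}\varphi_L*dW(u)$ and
$\zeta=z_L+P(\varphi_L*f)$, which is smooth in $x$. Then $w=h_L^f-\zeta$ solves
$\partial_tw=\nabla^2w+H(\nabla w+\nabla\zeta)$ pathwise. The solution is
global. This is clear for $q=1$. For $q>1$ the maximum principle bounds $w$. With
$\cL=\partial_t-\nabla^2-\nabla H(\nabla h_L^f)\cdot\nabla$, inequality
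(\ref{eq:coercive}) gives $\cL(w+\partial_ew)\le C$ for all unit vectors $e$, so
$\nabla w$ is bounded as well.

We use the Bou\'e-Dupuis formula \cite{BD}. For bounded measurable $\Phi$,
\begin{equation}
-\eps\log\E\,e^{-\Phi(h_L)/\eps}
=\inf_f\E\big[\tfrac12\|f\|_2^2+\Phi(h_L^f)\big], \label{eq:BD}
\end{equation}
where the infimum is over predictable $f$ with $\E\|f\|_2^2<\infty$.

\subsection{Gaussian analysis}

\begin{lemma}\label{lem:noise}
Every sequence $L\to\infty$ has a subsequence along which the following hold
almost surely. First, $\|z_L\|_1\to0$ and $\sup_L\|\nabla z_L\|_r<\infty$ for all
$r<\infty$. Second, if $p_L\to p$ in $L^1([0,T']\times\T)$, then on that set
\[
\liminf\int\psi H(p_L+\nabla z_L)\ge\int\psi K(p)
\quad\text{for all continuous }\psi\ge0,
\]
and $H(p_L+\nabla z_L)\rightharpoonup K(p)$ if this sequence is bounded in some
$L^r$ with $r>1$.
\end{lemma}

\begin{proof}
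The covariance of $\partial_iz_L(t,x)$ and $\partial_jz_L(t',x')$ is
\[
a_L^2L^{-d}\sum_{k\in2\pi\mathbb Z^d\setminus0}|\hat\varphi(k/L)|^2
\frac{k_ik_j}{2|k|^2}\,e^{ik\cdot(x-x')}
\big(e^{-|k|^2|t-t'|}-e^{-|k|^2(t+t')}\big).
\]
It is uniformly bounded, and it is $O(L^{-d})$ for $t\ne t'$. At coinciding
points with $t>0$ it is a Riemann sum that converges to the covariance of $Z$.
The corresponding sum without the factor $k_ik_j$ tends to zero, so $z_L\to0$.

By dominated convergence, $\int\psi F(\nabla z_L)\to\E F(Z)\int\psi$ in mean
square for continuous $\psi$ and continuous $F$ of polynomial growth. Along a
subsequence, therefore, the measures $dt\,dx\,\delta_{\nabla z_L(t,x)}$ converge
almost surely to $dt\,dx\otimes\mathrm{law}(Z)$, with all moments. Approximating
$p$ by continuous functions gives $F(p_L+\nabla z_L)\rightharpoonup\E F(p+Z)$ for
bounded Lipschitz $F$. Take $F=\min(H,M)$ and let $M\to\infty$.
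\end{proof}

Call $h$ \emph{regular} if $h$ and $\nabla h$ are continuous on $Q$, $h(0)=h_0$,
and $\cE(h)$ is bounded.

\begin{lemma}\label{lem:stable}
If $h$ is regular and $f=\cE(h)$, then $h_L^f\to h$ in $L^1(Q)$ in probability.
\end{lemma}

\begin{proof}
Work along a subsequence from Lemma~\ref{lem:noise}, and let $r=d+3$. The
difference $y=h_L^f-z_L-h$ satisfies
\[
y=PN_L+P\big[H(\nabla h+\nabla z_L+\nabla y)-H(\nabla h+\nabla z_L)\big],
\]
where $N_L=H(\nabla h+\nabla z_L)-K(\nabla h)+\varphi_L*f-f\rightharpoonup0$ in
$L^r$. By (P1), $\nabla PN_L\to0$ uniformly. As long as
$m(t)=\sup_x|\nabla y(t,x)|\le1$, we get
\[
m(t)^r\le o(1)+C\int_0^tm(u)^r\int_\T\big(1+|\nabla z_L(u)|^{q-1}\big)^r\,dx\,du .
\]
Gronwall's inequality gives $m\to0$ uniformly, and then $y\to0$.
\end{proof}

\subsection{Lower bounds on the cost}

\begin{lemma}\label{lem:cost}
Fix a realization and a subsequence as in Lemma~\ref{lem:noise}. Let
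$\frac12\|f_L\|_2^2\to A<\infty$ and put $v_L=h_L^{f_L}$.

(a) For any $q$, if $v_L\to h$ in $L^1(Q)$, then $S_-(h)\le A$.

(b) If $q<1+2/d$, a subsequence of $v_L$ converges in $L^1(Q)$ to some $h$ with
$S(h)\le A$.
\end{lemma}

\begin{proof}
We may assume $\varphi_L*f_L\rightharpoonup f$ in $L^2$, so that
$\frac12\|f\|_2^2\le A$. The function $w_L=v_L-z_L$ solves
\begin{equation}
\partial_tw_L-\nabla^2w_L=H(\nabla v_L)+\varphi_L*f_L. \label{eq:w}
\end{equation}

(a) Testing with $T-t$ shows that $\int(T-t)H(\nabla v_L)$ is bounded. Since $H$
is bounded below, the right side of (\ref{eq:w}) is bounded in
$L^1([0,T']\times\T)$ for each $T'<T$. By (P1), $\nabla w_L\to\nabla h$ in $L^1$
there. Lemma~\ref{lem:noise} now gives $K(\nabla h)\in L^1$ there, and
$\cE(h)\ge f\ge\min(f,0)$.

(b) We show that $w_L$ is bounded in $\cW$. This is the $L^2$ estimate of
\cite{CG}, but we need it with the rough term $\nabla z_L$ present, so we give a
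proof. Put $r_0=2$ and $1/r_{n+1}=q\,(1/r_n-1/(d+2))$. By (P2),
$y_1=w_L-P(\varphi_L*f_L)$ satisfies
\begin{equation}
|\partial_ty_n-\nabla^2y_n|\le C_n|\nabla y_n|^q+F_n,\qquad\|F_n\|_{r_n}\le C_n,
\label{eq:iter}
\end{equation}
with $n=1$ and $F_1=C(1+|\nabla z_L|^q+|\nabla P(\varphi_L*f_L)|^q)$. Given
(\ref{eq:iter}), write
$\partial_ty_n-\nabla^2y_n=\alpha\,(C_n|\nabla y_n|^q+F_n)$ with $|\alpha|\le1$.
Then $y_{n+1}=y_n-P(\alpha F_n)$ satisfies (\ref{eq:iter}) with
$F_{n+1}=C|\nabla P(\alpha F_n)|^q$.

Each step lowers $1/r_n$ by at least $q/(d+2)-(q-1)/2$, which is positive exactly
when $q<1+2/d$. After finitely many steps $r_n>d+2$ (if $r_n=d+2$, decrease it
slightly and continue). One more step gives a function $y$ with $y(0)=h_0$ and
$|\partial_ty-\nabla^2y|\le C(1+|\nabla y|^q)$.

For each fixed $L$ the gradient of $y$ is bounded, so the maximum principle
applies and gives $\|y\|_\infty\le C$ uniformly in $L$. Since $q<2$ and
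$\|\nabla y\|_4^2\le C\|y\|_\infty\|D^2y\|_2$,
\[
\|y\|_\cW\le C\big(1+\|\nabla y\|_{2q}^q\big)\le C\big(1+\|y\|_\cW^{q/2}\big).
\]
Hence $y$ is bounded in $\cW$. So are the subtracted potentials, and so is $w_L$.

Along a subsequence, $w_L\to h$ weakly in $\cW$ and $\nabla w_L\to\nabla h$ in
$L^1$. By (P2), $H(\nabla v_L)$ is bounded in $L^2$. Lemma~\ref{lem:noise} and
(\ref{eq:w}) then give $\cE(h)=f$.
\end{proof}

\subsection{Needle analysis}

In this subsection and the next, $q>1+2/d$. With $q'=q/(q-1)$ this reads
$q'<(d+2)/2$. A \emph{needle} is a large positive force on a very small ball. It
costs almost nothing, and the nonlinearity amplifies it. The difficulty is that
the amplification is unstable, so the strengths of many interacting needles must
be tuned at once.

We work in units of a small cell. Let $\rho=1/N$ and
$\T_N=\R^d/(N\mathbb Z)^d$, and let $C_j$ be the unit cube centered at the
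lattice point $j$. Consider
\begin{equation}
\partial_tV=\nabla^2V+\rho K(\nabla V)+g\quad\text{on }\T_N. \label{eq:cell}
\end{equation}
Our forces are smooth in $x$ and piecewise smooth in $t$. Solutions are global,
because $\sup|\nabla V|$ grows at rate at most $\sup|\nabla g|$.

\begin{lemma}\label{lem:needle}
Given $R\ge1$ and $\delta>0$, there are $\Lambda\ge1$ and $\rho_0>0$ with the
following property. Let $\rho<\rho_0$, let $V_0$ be smooth with
$|\nabla V_0|\le R$, and let $m:\T_N\to[0,R]$ satisfy $|\nabla m|\le\rho^{1/4}$.
Then there is a bounded force $g\ge0$ on $[0,\Lambda]\times\T_N$, of arbitrarily
small $L^2$ norm, such that
\[
|U(\Lambda)-m|\le\delta,\qquad|\nabla U(\Lambda)|\le C_R,\qquad
\sup_{t\le\Lambda}\max_j\int_{C_j}U(t)\le C_R .
\]
Here $U=V-\bar V\ge0$, where $V$ and $\bar V$ solve (\ref{eq:cell}) from $V_0$
with forces $g$ and $0$.
\end{lemma}

\begin{proof}
Set
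\[
\kappa=\frac1{d(q-1)+q},\quad\beta=d\kappa,\quad s=\rho^{\kappa/2},\quad
t_\eta=\eta^{\min(2,q')},\quad F=\eta^{-q'}\log^2(1/\eta).
\]
We choose $\Lambda$ and a tolerance $\mu\in(0,1)$ first, then $\rho$ small, and
the needle width $\eta$ last. Unless marked otherwise, constants do not depend on
$\rho$ or $\eta$. Take a smooth $\chi$ with
$\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$, and for $\theta\in[0,1]^{N^d}$ put
\[
g=F\,\mathbf 1_{t\le t_\eta}\sum_j\theta_j\,\chi\big((x-j)/\eta\big).
\]
Then $\int g^2\le CN^d\eta^{d-2q'+\min(2,q')}\log^4(1/\eta)$. The exponent of
$\eta$ is positive because $q'<(d+2)/2$ and $d\ge2$, so the cost vanishes as
$\eta\to0$.

The maximum principle gives $U\ge0$ and $|\nabla\bar V|\le R$. Put
$M_j(\theta)=\int_{C_j}U(s)$, $M=\max_jM_j$ and $A(t)=\max_xU(t,x)$. In Steps
1--4 we assume $M\le R+1$.

\emph{Step 1: earlier masses.} By convexity, $U$ is a supersolution of the linear
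equation with drift $\rho\nabla K(\nabla\bar V)=O(\rho)$. By (P3), over times at
most $s$ the kernel of that equation has $\int_{|x-y|\le1}k^b\,dx\ge1/2$. Hence
$\int_{C_j}U(t)\le C$ for all $j$ and all $t\le s$.

\emph{Step 2: bounds that do not depend on $\eta$.} We claim that
\begin{equation}
A(t)\le C(\rho t)^{-\beta}\quad(0<t\le s),\qquad
|\nabla V(s)|\le C(\rho s)^{-(d+1)\kappa}. \label{eq:smooth}
\end{equation}
We begin with a gradient bound of Bernstein type, as in \cite{BL}. Let
$\cL=\partial_t-\nabla^2-\rho\nabla K(\nabla V)\cdot\nabla$ and $t_0\ge t_\eta$.
For $t>t_0$ we have $\cL\partial_eV=0$, and (\ref{eq:coercive}) gives
$\cL U\le\rho(C-c|\nabla V|^q)$. So for $\lambda>0$ and $|e|=1$,
\[
\cL\big[\rho\lambda(t-t_0)\partial_eV+U\big]\le C\rho(1+\lambda^{q'}).
\]
Apply the maximum principle up to time $t=2t_0$, use $U\ge0$, and choose
$\lambda^{q'}=1+A(t_0)/(\rho t_0)$. This gives
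\begin{equation}
|\nabla V(t)|\le C\big(1+A(t/2)/(\rho t)\big)^{1/q}\qquad(t\ge2t_\eta).
\label{eq:bern}
\end{equation}

Let $\Xi=\sup_{t\le s}(\rho t)^\beta A(t)$, which is finite. For $t\le2t_\eta$ we
have $A(t)\le Ft_\eta=\eta^{-(q'-2)_+}\log^2(1/\eta)$. Moreover
$t_\eta^\beta Ft_\eta\to0$, since the inequality $2\beta>q'-2$ is equivalent to
$q>(d+2)/(d+1)$. So these times contribute at most $1$ to $\Xi$.

A nonnegative function with bounded cell masses and Lipschitz constant $\ell$ is
at most $C(1+\ell)^{d/(d+1)}$. Combine this with Step 1, (\ref{eq:bern}) and the
identity $\beta+1=(d+1)q\kappa$. We obtain
$\Xi\le1+C(1+\Xi)^{d/(q(d+1))}$, so $\Xi\le C$. Together with (\ref{eq:bern})
this proves (\ref{eq:smooth}).

\emph{Step 3: no needle has full strength.} Suppose $\theta_j=1$. By
(\ref{eq:H}) and Young's inequality, for any vector field $\alpha$,
\[
\partial_tU\ge\nabla^2U+\alpha\cdot\nabla U+g-C_\rho(1+|\alpha|^{q'}).
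\]
Lift $U$ to $\R^d$ and take $\alpha=-(x-j)/\omega(t)^2$, where
$\omega(t)^2=\eta^2+(t-t_\eta)_+$. Let $dX_u=\alpha(s-u,X_u)\,du+\sqrt2\,dB_u$
with $X_0=j$. Then $X_u$ is Gaussian with mean $j$. Its variance $\nu$ per
coordinate solves $\nu'=2-2\nu/\omega(s-u)^2$, so $\nu\le2\omega(s-u)^2$. Thus
$\E|\alpha|^{q'}\le C\omega^{-q'}$, and $X$ is within $\eta$ of $j$ with
probability at least $c$ while the force acts. It\^o's formula gives
\[
U(s,j)\ge cFt_\eta-C_\rho\int_0^s(1+\omega^{-q'})\,dt
\ge\eta^{-(q'-2)_+}\big[c\log^2(1/\eta)-C_\rho\log(1/\eta)\big].
\]
This diverges as $\eta\to0$, contradicting (\ref{eq:smooth}). So $\theta_j<1$ for
all $j$.

\emph{Step 4: a cell without a needle stays almost empty.} Suppose $\theta_j=0$,
and let $x_0\in C_j$. No force acts within distance $1/4$ of $x_0$. For a large
integer $n$ define, on the set where $D>0$,
\[
B=\mu(32D)^{-n},\qquad D=\tfrac1{16}-\int_0^t\gamma-|x-x_0|^2,\qquad
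\gamma(t)=C_1\big[(\rho t)^{-\beta/n}+\rho(\rho t)^{\kappa-1}\big].
\]
Since $\beta(q-1)=1-q\kappa$, we can fix $n$ so large that
$\beta(q-1)(1+1/n)\le1-\kappa$ and $\frac\kappa2(1-\beta/n)>\beta/n$. The second
condition ensures that, for any fixed $C_1$, we have $\int_0^s\gamma\le1/32$ when
$\rho$ is small.

Initially $U<B$, and $B$ is infinite where $D=0$. At a first contact point with
$t\le s$, the equality $B=U$ and (\ref{eq:smooth}) give
$1/D\le C(\rho t)^{-\beta/n}$ and $|\nabla B|^{q-1}\le C(\rho t)^{\kappa-1}$.
Here $C$ depends on $\mu$ and $n$ but not on $C_1$. At that point
\[
\partial_tU\le\nabla^2B+C\rho|\nabla B|\big(1+|\nabla B|^{q-1}\big)
\le C\frac BD\big[(\rho t)^{-\beta/n}+\rho(\rho t)^{\kappa-1}\big].
\]
For $C_1$ large this is less than $\partial_tB=n\gamma B/D$, which is impossible.
Hence $U(s,x_0)\le B(s,x_0)\le\mu$, and $M_j\le\mu$.

\emph{Step 5: tuning.} Let $m_j=m(j)$ and
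$\sigma(\theta)=\min(1,(R+1-M(\theta))_+)$. Consider the continuous map that
sends each $\theta_j$ to the point of $[0,1]$ nearest to
$\theta_j+\sigma m_j-M_j$. By Brouwer's theorem it has a fixed point. At this
point
\[
\theta_j>0\ \Rightarrow\ M_j\le\sigma m_j,\qquad
\theta_j<1\ \Rightarrow\ M_j\ge\sigma m_j .
\]
Suppose $\sigma=0$. Since $\theta_j>0$ implies $M_j>0$, all $\theta_j$ vanish.
But then $M=0$ and $\sigma=1$, a contradiction. So $\sigma>0$, hence $M<R+1$, and
Steps 1--4 apply.

By Steps 3 and 4, for each $j$ either $M_j=\sigma m_j$ or
$\sigma m_j\le M_j\le\mu$. In both cases $M_j\le R$, so $\sigma=1$. Therefore
$|M_j-m_j|\le\mu$ for every $j$.

\emph{Step 6: linear spreading.} For $t\ge s$ there is no force, and
$\sup|\nabla V|$ does not increase. The function $U$ solves the linear equation
with drift $b=\rho\int_0^1\nabla K(\nabla\bar V+u\nabla U)\,du$. By
(\ref{eq:smooth}) and the identity $(d+1)(q-1)\kappa=1-\kappa$,
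\[
|b|\le C\rho(\rho s)^{\kappa-1}\le C\rho^{\kappa/2}.
\]
Now (P3) gives the stated bounds on the cell masses and on $\nabla U(\Lambda)$.
It also gives $U(\Lambda)=e^{(\Lambda-s)\nabla^2}U(s)+o(1)$ uniformly as
$\rho\to0$. On each cell, $U(s)-m$ has integral $O(\mu+\rho^{1/4})$ and $L^1$
norm $O(R)$. Replacing the heat kernel on each cell by its value at the center,
we find
\[
|U(\Lambda)-m|\le C\big(\mu+R\Lambda^{-1/2}+\Lambda^{1/2}\rho^{1/4}\big)+o(1).
\]
This is at most $\delta$ for $\Lambda$ large, $\mu$ small and then $\rho$ small.
\end{proof}

\subsection{The one sided action}

\begin{proposition}\label{prop:relax}
Let $q>1+2/d$ and $S_-(h)<\infty$. Then there are regular $v_n\to h$ in $L^1(Q)$
with $\limsup S(v_n)\le S_-(h)$.
\end{proposition}

\begin{proof}
\emph{Reduction to smooth $h$.} Let $\cE(h)\ge-f$ with $0\le f\in L^2$. For $t<0$
extend $h$ by $h_0$ and $f$ by $C_0=\sup|\nabla^2h_0+K(\nabla h_0)|$. The
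inequality then holds on $(-\infty,T)\times\T$. Convolve with a smooth
probability density supported in $(\tau,2\tau)\times B_\tau$. By Jensen's
inequality, the resulting smooth functions satisfy $\cE(h^\tau)\ge-f^\tau$ on $Q$.

For $u\in(0,1)$ put $G=u^{-1}(h_0-(1-u)h^\tau(0))$, which tends to $h_0$ in $C^2$
as $\tau\to0$. The function $\tilde h=(1-u)h^\tau+uG$ has $\tilde h(0)=h_0$. By
concavity, $\cE(\tilde h)\ge-f^\tau-u(C_0+1)$ for small $\tau$. Let $\tau\to0$
and then $u\to0$. We see that it suffices to treat smooth $h$ and $f$ with
$h(0)=h_0$ and
\[
0<J_-\le J:=\cE(h)+f\le J_+\quad\text{on }Q,
\]
and to find a regular $v$ close to $h$ with $\|\cE(v)\|_2\le\|f\|_2+o(1)$.

\emph{Construction.} Apply Lemma~\ref{lem:needle} with
$R=\|\nabla h\|_\infty+J_++1$ and $\delta=\min(1/2,J_-/4)$. We build $v$ on the
time steps $t_k=k\rho$ so that $y=h-v$ satisfies
\begin{equation}
0\le y(t_k)\le R\rho,\qquad|\nabla y(t_k)|\le\rho^{1/4}. \label{eq:ind}
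\end{equation}
This holds for $k=0$. Given (\ref{eq:ind}), the rescaled height
$V(t,x)=\rho^{-1}v(t_k+\rho^2t,\rho x)$ obeys Eq.~(\ref{eq:cell}). On
$[t_k,t_k+\Lambda\rho^2]$ we apply the force of the lemma with
$m(x)=\rho^{-1}y(t_k,\rho x)$. During this time $h$ and the unforced solution
move by $O(\Lambda\rho^2+\Lambda^{1/2}\rho^{5/4})=o(\rho)$, by (\ref{eq:ind}). So
$\int_\T|y|\le C\rho$ throughout this phase. At its end, $|y|\le2\delta\rho$ and
$|\nabla v|\le C$.

For the rest of the step we apply the force $-f$. The gradient of $v$ stays
bounded, and $\partial_ty=\nabla^2y+b\cdot\nabla y+J$ with $|b|\le C$. The
maximum principle gives
\[
J_-(\rho-\Lambda\rho^2)-2\delta\rho\le y(t_{k+1})\le J_+\rho+2\delta\rho,
\]
and (P3) gives $|\nabla y(t_{k+1})|\le C\rho^{1/2}$. For small $\rho$ this is
(\ref{eq:ind}) at $t_{k+1}$. On a last, incomplete step we use only $-f$.

The resulting $v$ is regular and $\|v-h\|_1\le C\rho$. Its force equals $-f$
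outside the needle phases. At fixed $\rho$, the finitely many needle forces can
be given arbitrarily small $L^2$ norm.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\Phi_M(v)=M\min(1,\|v-h\|_1)$, and let $\delta<1$.

\emph{Upper bound.} Suppose that for every $M$ the lower limit of (\ref{eq:BD})
with $\Phi=\Phi_M$ is at most $A<\infty$. Choose $L_n\to\infty$ and controls
$f_n$ with $\E[\frac12\|f_n\|_2^2+\Phi_n(h_{L_n}^{f_n})]\le A+1/n$. Along a
subsequence, $h_{L_n}^{f_n}\to h$ almost surely and Lemma~\ref{lem:noise} holds.
Lemma~\ref{lem:cost} gives $I(h)\le\liminf\frac12\|f_n\|_2^2$ almost surely, so
$I(h)\le A$ by Fatou's lemma. Since
$\PP(\|h_L-h\|_1<\delta)\le e^{M\delta/\eps}\,\E e^{-\Phi_M(h_L)/\eps}$, the upper
bound in (\ref{eq:tube}) follows on letting $L\to\infty$, $\delta\to0$ and
$M\to\infty$ in this order.

\emph{Lower bound.} For regular $h$, take $f=\cE(h)$ in (\ref{eq:BD}).
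Lemma~\ref{lem:stable} gives
\[
e^{-(S(h)+o(1))/\eps}\le\E e^{-\Phi_M(h_L)/\eps}
\le\PP(\|h_L-h\|_1<\delta)+e^{-M\delta/\eps}.
\]
Taking $M\delta>S(h)$ proves the lower bound $-S(h)$. For $q>1+2/d$,
Proposition~\ref{prop:relax} turns this into the bound $-S_-(h)$ for all $h$. For
$q<1+2/d$, the functional $S$ is continuous on $\{h\in\cW:h(0)=h_0\}$ by (P2),
and smooth functions are dense in this set.

\emph{Full principle for $q<1+2/d$.} Apply the estimate in
Lemma~\ref{lem:cost}(b) to smooth approximants, with $K$ in place of $H$ and
without noise or mollifier. It shows that the level sets of $S$ are bounded in
$\cW$ and compact in $L^1$. For bounded continuous $\Phi$,
Lemma~\ref{lem:cost}(b) and Fatou's lemma show that the lower limit of
(\ref{eq:BD}) is at least $\inf(S+\Phi)$. For a closed set $\mathcal C$ take
$\Phi=M\min(1,\mathrm{dist}(\cdot,\mathcal C)/\delta)$, and let $M\to\infty$ and
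$\delta\to0$. This gives the upper bound $-\inf_{\mathcal C}S$. The bound for
open sets follows from (\ref{eq:tube}). \hfill$\square$

\section{Conclusion}

We have found the exact height action of Eq.~(\ref{eq:model}) whenever
$q\ne1+2/d$. For the two standard nonlinearities,
\[
\left\{\begin{array}{lll}
\text{geometric }(q=1), & d\ge2: & \text{classical action }S,\\
\text{quadratic }(q=2), & d\ge3: & \text{one sided action }S_-.
\end{array}\right.
\]
In general the classical action has the critical dimension $2/(q-1)$, so the
small gradient expansion is not harmless at the level of large deviations. In
this scaling the modes at the cutoff only replace $H$ by $K$, which for quadratic
$H$ is a shift of the growth velocity. The separate stiffness term $(\nabla h)^2$
proposed in \cite{Goldstein} does not appear.

We have not determined the action at the threshold $q=1+2/d$, which includes the
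quadratic equation in $d=2$. There our proof gives an upper bound with $S_-$ and,
for regular histories, a lower bound with $S$. These agree whenever $h$ is
regular and $\cE(h)\le0$. Our results also say nothing about roughness when the
asymmetry is held fixed as $L\to\infty$.

\appendix
\part*{Supplementary information}
\section*{KPZ with multiplicative noise}

\subsection{Main idea}

If the deposition rate itself fluctuates, its noise carries the geometric factor
$\sigma(p)=\sqrt{1+|p|^2}$ \cite{Goldstein}. Steep parts of the surface are then
cheap to move in either direction. We show that for $d\ge2$ this removes the
whole action. Singular histories have also been found for the
Kipnis-Marchioro-Presutti process, whose mobility is likewise quadratic
\cite{Heydecker}.

\subsection{Equation of motion for two sources of noise}

Let $H=\Gamma\sigma$ and $a_L\to0$, so that $K=H$. For a constant $\gamma\ge0$
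and independent cylindrical Wiener processes $W_1,W_2$, consider the It\^o
equation
\begin{equation}
dh_L=\big[\nabla^2h_L+H(\nabla h_L)\big]dt+\sqrt\eps\,
\big[\sigma(\nabla h_L)\,\varphi_L*dW_1+\gamma\,\varphi_L*dW_2\big],\qquad
h_L(0)=h_0. \label{eq:mult}
\end{equation}
The coefficients are Lipschitz and $\eps\int\varphi_L^2=a_L^2\int\varphi^2\to0$.
For large $L$ the equation is therefore monotone and coercive, and it has a
unique variational solution \cite{KR}.

\subsection{Action for the equation with multiplicative noise}

The formal action is $\frac12\int\cE(h)^2/(\sigma(\nabla h)^2+\gamma^2)$. The true
action is zero.

\begin{theorem}\label{thm:mult}
Let $d\ge2$ and let $h_L$ solve (\ref{eq:mult}). For every $h\in L^1(Q)$ and
$\delta>0$, we have $\eps\log\PP(\|h_L-h\|_1<\delta)\to0$.
\end{theorem}

\begin{proof}
\emph{Step 1: regular histories.} For regular $v$, shift $W_1$ by the bounded
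control $f=\cE(v)/\sigma(\nabla v)$, and let $y=h_L^f-v$. It\^o's formula and the
Lipschitz bounds give, for large $L$,
\[
\frac d{dt}\E\int_\T y^2\le C\,\E\int_\T y^2+C\int_\T(\varphi_L*f-f)^2+Ca_L^2 .
\]
So $y\to0$. As in the proof of Theorem~\ref{thm:main}, every ball around $v$ then
has probability at least $e^{-(\mathcal A(v)+o(1))/\eps}$, where
$\mathcal A(v)=\frac12\int\cE(v)^2/\sigma(\nabla v)^2$. Smooth $h$ with
$h(0)=h_0$ are dense in $L^1(Q)$. It suffices to approximate such an $h$ by
regular $v$ with $\mathcal A(v)\to0$.

\emph{Step 2: a point source is free.} Let $\bar v$ be a smooth solution of
$\cE(\bar v)=0$ near time $t_0$, and let $m\ne0$. On $[t_0,t_0+\eta^2]$ put
$v=\bar v+u$, where
\[
u=m\,\pi^{-d/2}\eta^{-d}\,\alpha\,e^{-|X|^2},\qquad X=\frac{x-x_0}\eta,\qquad
\alpha=\frac{e^{\lambda(t-t_0)/\eta^2}-1}{e^\lambda-1},\qquad
\lambda=(d+1)\log\frac1\eta .
\]
We cut $u$ off smoothly at distance $1/4$ from $x_0$, which produces errors of
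order $e^{-c/\eta^2}$. Then
$\cE(v)=\partial_tu-\nabla^2u-[H(\nabla v)-H(\nabla\bar v)]$. The bracket is at
most $C\sigma(\nabla v)$ in size and contributes $O(\eta^2)$ to $\mathcal A$.
With $Y=\eta^{-d-1}\alpha e^{-|X|^2}$ we have
\[
|\partial_tu|+|\nabla^2u|\le C\lambda\eta^{-1}(1+|X|^2)\big(Y+e^{-|X|^2}\big),
\qquad\sigma(\nabla v)^2\ge c\,(1+Y^2|X|^2).
\]
The remaining cost is therefore at most
\[
C\lambda^2\eta^d\Big[1+\int_{\R^d}(1+|X|^2)^2
\min\big(e^{2\lambda-2|X|^2},|X|^{-2}\big)\,dX\Big]
\le C\eta^d\lambda^{(d+6)/2}\to0 .
\]
The condition $d\ge2$ is used near $X=0$. On the same time interval, $\cE(v)$
converges weakly to $m\delta_{(t_0,x_0)}$. Its $L^1$ norm is at most $C_d|m|$ for
small $\eta$.

\emph{Step 3: many sources.} Choose finite sums of signed point masses, at
distinct times in $(0,T)$, that have bounded total variation and converge weakly
to $\cE(h)$. Create the masses in time order by Step 2, choosing each $\eta$
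after the previous ones, and apply no force in between. This gives regular $v_n$
with $\mathcal A(v_n)\to0$, such that $\cE(v_n)$ is bounded in $L^1$ and tends to
$\cE(h)$ weakly as a measure.

By (P1), $P\cE(v_n)\to P\cE(h)$ in $L^1(0,T;W^{1,1}(\T))$. We have
$v_n=e^{t\nabla^2}h_0+PH(\nabla v_n)+P\cE(v_n)$, and the same identity for $h$.
Since $H$ is Lipschitz, $v\mapsto PH(\nabla v)$ is a contraction on this space
once the norm carries a weight $e^{-Ct}$. Hence $v_n\to h$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{KPZ} M. Kardar, G. Parisi and Y.-C. Zhang, Phys. Rev. Lett. \textbf{56},
889 (1986).
\bibitem{Corwin} I. Corwin, Random Matrices Theory Appl. \textbf{1}, 1130001 (2012).
\bibitem{MSR} P. C. Martin, E. D. Siggia and H. A. Rose, Phys. Rev. A \textbf{8},
423 (1973).
\bibitem{OM} L. Onsager and S. Machlup, Phys. Rev. \textbf{91}, 1505 (1953).
\bibitem{Goldstein} G. Goldstein, \emph{Classical action for the height within
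the Kardar-Parisi-Zhang (KPZ) equation for surface growth}, arXiv preprint
(March 2024).
\bibitem{Fogedby} H. C. Fogedby, \emph{The Kardar-Parisi-Zhang equation in the
weak noise limit: pattern formation and upper critical dimension},
arXiv:cond-mat/0510268.
\bibitem{MSV} B. Meerson, P. V. Sasorov and A. Vilenkin, \emph{Nonequilibrium
steady state of a weakly-driven Kardar-Parisi-Zhang equation}, arXiv:1712.10186.
\bibitem{LinTsai} Y. Lin and L.-C. Tsai, Commun. Math. Phys. \textbf{386}, 359
(2021).
\bibitem{LeDoussal} P. Le Doussal, \emph{Weak noise large deviations of the 2d
stochastic heat equation}, arXiv:2612.36338.
\bibitem{KK} I. V. Kolokolov and S. E. Korshunov, \emph{Universal and
non-universal tails of distribution functions in the directed polymer and KPZ
problems}, arXiv:0805.0402.
\bibitem{CG} M. Cirant and A. Goffi, \emph{Maximal $L^q$-regularity for parabolic
Hamilton-Jacobi equations and applications to Mean Field Games}, arXiv:2007.14873.
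\bibitem{BSW} M. Ben-Artzi, P. Souplet and F. B. Weissler, J. Math. Pures Appl.
\textbf{81}, 343 (2002).
\bibitem{FG} B. Fehrman and B. Gess, \emph{Non-equilibrium large deviations and
parabolic-hyperbolic PDE with irregular drift}, arXiv:1910.11860.
\bibitem{Heydecker} D. Heydecker, \emph{Pathological large deviations of the KMP
process in dimension $d\ge2$}, arXiv:2605.26652.
\bibitem{MFT} L. Bertini, A. De Sole, D. Gabrielli, G. Jona-Lasinio and
C. Landim, Rev. Mod. Phys. \textbf{87}, 593 (2015).
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva,
\emph{Linear and Quasilinear Equations of Parabolic Type} (AMS, 1968).
\bibitem{BD} M. Bou\'e and P. Dupuis, Ann. Probab. \textbf{26}, 1641 (1998);
A. Budhiraja and P. Dupuis, Probab. Math. Statist. \textbf{20}, 39 (2000).
\bibitem{BL} S. Benachour and P. Lauren\c{c}ot, Comm. Partial Differential
Equations \textbf{24}, 1999 (1999).
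\bibitem{KR} N. V. Krylov and B. L. Rozovskii, J. Soviet Math. \textbf{16}, 1233
(1981).
\end{thebibliography}
\end{document}
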